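\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assume}{Assumption}
\newcommand{\case}[1]{\smallskip\par\noindent{\em Case #1:~}}
\newcommand{\CC}{\mathcal C}
\newcommand{\Ball}{\mathrm{Ball}}

\title{Recognizing Map Graphs in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A map graph records which nations of a map touch, where one common boundary point counts as touching. We show that a graph with $n$ vertices and $m$ edges can be tested for this property, and a map constructed, in $O(n+m)$ time. For every fixed $k$ we also give $O(n)$-time algorithms for maps in which at most $k$ nations meet at a point, with holes either allowed or forbidden.
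\end{abstract}

\section{Introduction}

\subsection{Motivation and Definition}

Imagine an atlas whose pictures have been lost. Only the index remains, listing for each nation the nations that it touches. Can we tell whether the index is consistent, and if so, redraw the map? When touching means sharing a stretch of border, this is planarity testing, which takes linear time~\cite{HT74}. Chen, Grigni and Papadimitriou~\cite{CGP} asked what happens when a common corner is enough. We show that linear time still suffices.

\begin{definition}
A {\em map} of a graph $G$ assigns to its vertices closed discs in the sphere, called {\em nations}, which have disjoint interiors and intersect exactly when the vertices are adjacent. It is a {\em $k$-map} if no point lies in more than $k$ nations, and it is {\em hole-free} if the nations cover the sphere. A graph with such a map is a {\em map graph}, a {\em $k$-map graph}, or a {\em hole-free $k$-map graph}, accordingly.
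\end{definition}

\subsection{Examples}

Two examples show why the map cannot simply be read off the graph. First, the nations of $K_{3s}$ may all meet at one point, or they may form three groups of $s$, with every two groups meeting at a point~\cite{CGP}. So map graphs can be dense, and even the points where many nations meet are not determined.

Second, take vertices $t_1,\ldots,t_s$, adjacent when their indices differ by at most two, and join two further vertices $y,z$ to all of them (see~\cite{Br23}). We may let $t_{i-1},t_i,t_{i+1}$ meet $y$ at a point for each even $i$, and meet $z$ for each odd $i$. We may also exchange $y$ and $z$. So two maps of one graph can disagree all along an arbitrarily long strip.

\subsection{Summary of Results}

The main theorem of~\cite{CGP} is an $O(n^3)$-time algorithm for hole-free 4-map graphs. Brandenburg extended it to 4-maps with holes~\cite{Br19}, and later reported and repaired errors in the hole-free algorithm~\cite{Br23}; the bound remained cubic. For general map graphs, Thorup~\cite{T98} announced a polynomial-time algorithm whose exponent has been estimated at 120, and no full version has appeared. Linear-time algorithms are known for maps with an outerplanar witness~\cite{MRS} and for graphs of bounded treewidth~\cite{ABD}. The latter paper lists every fixed $k\ge5$ as open, with or without holes. We prove:

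\begin{theorem}\label{thm:main}
There are deterministic algorithms that, given a graph with $n$ vertices and $m$ edges, decide
\begin{enumerate}
\item whether it is a map graph, in $O(n+m)$ time;
\item for any fixed $k\ge3$, whether it is a $k$-map graph, and whether it is a hole-free $k$-map graph, in $O(n)$ time.
\end{enumerate}
When the answer is yes, they return the map, in the form of a witness, within the same time.
\end{theorem}

The model is a RAM with $O(\log n)$-bit words. Each algorithm contains a finite table, which we prove to exist but do not list, and the constants are enormous. The theorem does not cover hole-free maps with unbounded $k$.

The algorithm repeatedly shrinks vertex sets of bounded size, like the reduction algorithms for bounded treewidth~\cite{ACPS,BF}. We have two kinds of reduction. One is a version of protrusion replacement~\cite{BFL} for dense cuts, and the other is a version of the irrelevant vertex technique~\cite{RS,GKST}. Baste, Sau and Thilikos~\cite{BST} combine these two techniques for minor-closed classes. Map graphs are not minor-closed, and most of our work goes into showing that the reductions are correct and can be found in bulk.

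Section~\ref{sec:fund} collects facts about witnesses, and Section~\ref{sec:alg} presents the algorithm. Sections~\ref{sec:pocket} through~\ref{sec:many} prove the three lemmas on which it rests. Section~\ref{sec:time} contains the time analysis.

\section{Witness Fundamentals}\label{sec:fund}

\subsection{Witnesses}

We call the vertices of $G$ {\em nations}, and write $N(u)$ and $N[u]$ for open and closed neighborhoods in $G$. A {\em witness} of $G$ is a simple bipartite graph $H$ drawn in the sphere, with the nations on one side and {\em points} on the other, such that two nations are adjacent in $G$ exactly when they share a point. Then $G$ is the {\em half-square} of $H$. A nation is {\em on} the points adjacent to it. In a {\em $k$-witness} all points have degree at most $k$. A witness is {\em full} if every face is bounded by a 4-cycle.

\begin{theorem}[\cite{CGP}; see also \cite{ABD}]\label{thm:wit}
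Let $G$ have $n\ge3$ vertices and let $3\le k\le\infty$. Then $G$ is a $k$-map graph if and only if it has a $k$-witness, and a hole-free $k$-map graph if and only if it has a full $k$-witness. From any witness one can delete points so as to leave a witness with fewer than $8n$ edges.
\end{theorem}

A full witness can also be made this sparse. Deleting a point of degree two leaves a full witness, and when no such point remains, Euler's formula allows at most $6n$ edges.

{From} now on we fix one of the problems in Theorem~\ref{thm:main}. A witness is {\em valid} if it is a $k$-witness, where $3\le k\le\infty$; in the {\em hole-free case}, $k$ is finite and the witness must also be full. Let $\CC$ be the class of connected graphs with a valid witness. All constants depend only on $\CC$.

A face is {\em dominated} if some nation on its boundary is adjacent in $G$ to all the other nations on its boundary.

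\begin{lemma}\label{lem:fill}
Let $H$ be a connected plane bipartite multigraph whose half-square $G$ is 2-connected. Suppose each point has between $2$ and $k$ distinct neighbors, and every face is dominated. Then $G$ has a full $k$-witness.
\end{lemma}

\begin{proof}
No nation occurs twice around a face, since it would be a cut vertex of $G$. In each face with more than three nations, join the dominating nation to the others by new points of degree two. Now every face has at most three nations, and these are pairwise adjacent. If there are parallel edges at a nation $w$, delete one. The merged face is dominated by $w$, and we divide it as before. Eventually the graph is simple and its faces have length four or six. Put a new point of degree three in each face of length six.
\end{proof}

\subsection{Cuts of Small Order}

\begin{lemma}\label{lem:hub}
For every $s$ there is an $h=h(s)$ with the following property. Let $x_1,\ldots,x_h$ be distinct nations and $y_1,\ldots,y_h$ be distinct nations, with $x_i\in N[y_j]$ whenever $i\ne j$. Then in any witness, some point is adjacent to both $x_i$ and $y_i$ for at least $s$ indices $i$.
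\end{lemma}

\begin{proof}
Keep a third of the indices so that $x_i\ne y_j$ for $i\ne j$. Restrict the witness to these nations and make it sparse by Theorem~\ref{thm:wit}. For at least half of the kept indices, both $x_i$ and $y_i$ now have degree at most 64. Number the points at each nation. Color a pair $i<j$ of such indices by some $(\alpha,\beta)$ for which the $\alpha$th point of $x_i$ is the $\beta$th point of $y_j$. If $h$ is large, Ramsey's theorem gives $s+2$ indices whose pairs have one color. The points named by these pairs all coincide, and the middle $s$ indices are as required.
\end{proof}

Let $S$ be a set of nations. The {\em trace} of a nation $v\notin S$ is $N(v)\cap S$, and the {\em order} of $S$ is the number of distinct nonempty traces. A set $B$ of vertices of a witness {\em separates} $S$ if it meets every path $a\,p\,b$ with $a\in S$ and $b\notin S$. In that case the trace of $v\notin B$ is determined by $|B|$ bits, so $S$ has order at most $2^{|B|}+|B|\le2^{|B|+1}$.

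For a converse we must simplify the witness. A {\em private pair} of a point $p$ is a pair of nations whose only common point is $p$. Consider two operations:
\begin{itemize}
\item If a nation on $p$ is in no private pair of $p$, delete its edge to $p$.
\item If $p$ has degree at least three and a nation $c$ on $p$ is in all its private pairs, replace $p$ by points of degree two joining $c$ to each other nation on $p$.
\end{itemize}
Both preserve planarity and the half-square, and both decrease $\sum_p\deg(p)^3$. A witness is {\em tight} if neither applies.

\begin{lemma}\label{lem:cut}
For every $\tau$ there is a $t$ with the following property. Let $H$ be a tight witness, or a $k$-witness if $k$ is finite. Then every set $S$ of order at most $\tau$ is separated by at most $t$ vertices of $H$.
\end{lemma}

\begin{proof}
It suffices to bound the number of disjoint paths $a_i\,p_i\,b_i$ with $a_i\in S$ and $b_i\notin S$. Suppose there are very many. Color a nation outside $S$ by its trace, and a nation of $S$ by the set of traces containing it. Adjacency across the cut depends only on colors. If $k$ is finite, we take many paths with the same end colors, and Lemma~\ref{lem:hub} gives a point of degree more than $k$.

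So let $H$ be tight. Choose private pairs $\{a_i,c_i\}$ and $\{b_i,d_i\}$ of $p_i$. If $c_i=d_i$, also choose a private pair $\{e_i,f_i\}$ of $p_i$ avoiding $c_i$. By passing to a large subfamily we may assume the following. The equality $c_i=d_i$ holds for all $i$ or for none. Each of the sequences $a,b,c,\ldots$ stays on one side of the cut, has one color, and is either {\em fixed} (constant) or {\em moving} (injective). Moving nations with different indices are distinct from each other and from the fixed nations.

If $x$ and $y$ are moving sequences on opposite sides, then every $x_i$ is adjacent to every $y_j$. By Lemma~\ref{lem:hub}, after thinning again, there is a point $q(x,y)$, different from each $p_i$, which is adjacent to all $x_i$ and $y_i$. In particular the members of a moving private pair are on the same side. Call these points and the fixed nations {\em anchors}. The sets formed by $p_i$ and the moving nations of index $i$ are disjoint and connected, and each is adjacent to every anchor. Since $H$ has no $K_{3,3}$ minor, there are at most two anchors.

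Let $c^*$ be $c$ if $c$ is fixed and $q(c,b)$ otherwise. Let $d^*$ be $d$ if $d$ is fixed and $q(a,d)$ otherwise. By privacy, $q(a,b)$, $c^*$ and $d^*$ are three distinct anchors, unless $c=d$ is fixed. In that case, if $e$ or $f$ is fixed, it is a third anchor beside $c$ and $q(a,b)$. Otherwise take $y\in\{a,b\}$ on the side opposite to $e$ and $f$. Then $c$, $q(e,y)$ and $q(f,y)$ are distinct anchors. Each case is a contradiction.
\end{proof}

\section{Recognizing Map Graphs}\label{sec:alg}

\subsection{Definitions}

The {\em pattern} of a set $S$ in $G$ consists of $G[S]$ and the family of nonempty traces on $S$. A {\em host} of the pattern is any graph that induces the same graph on $S$ and whose nonempty traces on $S$ all belong to this family.

\begin{definition}
A {\em reduction} for a pattern is a graph $F'$ on a proper subset $S'$ of $S$. We apply it to a host by deleting $S-S'$ and replacing the edges within $S'$ by those of $F'$. It is {\em safe} if, for every host, the result is in $\CC$ exactly when the host is.
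\end{definition}

Reducing one set can only remove traces from a disjoint set. So safe reductions on disjoint sets may be applied together, in any order.

\subsection{Making Progress}

\begin{lemma}\label{lem:pocket}
There is a nondecreasing function $L$ such that every set of order at most $\tau$ with more than $L(\tau)$ nations has a safe reduction.
\end{lemma}

We call such a set a {\em pocket}, and we put $\lambda=L(2^7)$. Given an induced cycle $C$ of $G$, a nation not on $C$ is {\em wide} if it has two nonadjacent neighbors on $C$, and {\em narrow} otherwise.

\begin{definition}\label{def:island}
A set $S$ is an {\em island} if it contains no pocket, and it has the same pattern in some graph $G_0\in\CC$ with a valid witness $H_0$ containing nested cycles $\Theta,D,D_0$ (outermost first) such that:
\begin{enumerate}
\item $S$ is the set of nations on or inside $\Theta$.
\item The nations of $D$ form an induced cycle $C$ of length at least $\lambda+4$, at distance at least three in $G_0$ from the nations of $\Theta$.
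\item Outside $D$, no nation is wide and no point is adjacent to two nations of $C$.
\item At least two nations lie inside $D_0$. All nations on or inside $D_0$ are at distance at least $\lambda+10$ from $C$ in $G_0$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:island}
Every island has a safe reduction.
\end{lemma}

A set is {\em reducible} if it contains a pocket or is an island. This depends only on its pattern, so for sets of bounded size it can be looked up, together with a safe reduction, in a finite table.

Some pockets consist of many similar pieces. A {\em signature} of a list $A=(u_1,\ldots,u_s)$ of nations is a list of sets $(\sigma_1,\ldots,\sigma_s)$ with $\sigma_j-A=N(u_j)-A$ for all $j$. A list has at most $2^{s^2}$ signatures. The union of disjoint lists with a common signature has order at most $2^s$.

\subsection{Sketch of the Algorithm}

We treat the components of the input separately; in the hole-free case we reject a disconnected input. The algorithm uses constants $\mu$, $\nu=L(2^\mu)+1$, $\varepsilon$, $d$ and $r\ge\mu\nu$, chosen in Section~\ref{sec:many}. Let $G$ be the current graph and $n$ its number of vertices. If $n<1/\varepsilon$ we finish by exhaustive search. Otherwise we perform the following {\em round}.

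\begin{enumerate}
\item Find the least $\Delta$ such that at most $\varepsilon n$ nations have degree above $\Delta$. Call these nations {\em high} and the others {\em low}.

\item For each low $u$ define a set $\Gamma(u)$. If $\deg(u)\le d$, it is $N(u)$. Otherwise it is the union of the sets $N[u]-N[u']$ over all low neighbors $u'$ of $u$ with $|N[u]\mathbin{\triangle}N[u']|\le d$. Reject if some $|\Gamma(u)|$ exceeds $h(1)d$. Let $\Gamma$ be the graph on the low nations that joins each $u$ to the low members of $\Gamma(u)$. Remove from $\Gamma$ all vertices of degree above $2h(1)d/\varepsilon$; there are at most $\varepsilon n$ of them.

\item Greedily select a maximal family of disjoint reducible sets among the connected sets of $\Gamma$ with at most $r$ vertices.

\item Group by signature the lists of at most $\mu$ nations that are connected in $\Gamma$. Scan each group, collecting disjoint lists that avoid all selected sets. Whenever $\nu$ lists have been collected, select their union, which is a pocket, and start a new collection.

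\item If the selected sets cover at most $\varepsilon n$ nations, reject. Otherwise reduce them all.
\end{enumerate}

\begin{lemma}\label{lem:progress}
The constants can be chosen so that a round never rejects a graph of $\CC$.
\end{lemma}

Lemmas~\ref{lem:pocket}, \ref{lem:island} and~\ref{lem:progress} show that the algorithm is correct. Each completed round deletes at least $\varepsilon n/r$ nations.

\section{Shrinking Pockets}\label{sec:pocket}

Here we prove Lemma~\ref{lem:pocket}. We use the composition theorem for monadic second-order (MSO) logic~\cite{CE}: structures with a fixed finite vocabulary and at most $t$ numbered terminals have finitely many MSO types of quantifier rank $q$, and the type of two structures glued along their terminals depends only on the two types.

Let $S$ have order at most $\tau$, and number its traces. Color each nation outside $S$ by the number of its trace (0 if empty), and each nation of $S$ by the set of numbers of the traces containing it. Let $F$ be the colored graph $G[S]$. A host is determined by $F$ and the colored graph outside $S$.

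Consider the structure consisting of these two colored graphs and a bipartite graph $H$ between the nations and some points. One MSO sentence says that the host is connected and that $H$ can be drawn as a valid witness of it. Indeed, planarity is expressed by Kuratowski's theorem. Also $H$ can be drawn as a full witness exactly when it is 2-connected and planar, and no further edge from a nation to a point preserves planarity. This is because a face $w_1w_2w_3\ldots$ of length at least six admits one of the chords $w_1w_4$ and $w_2w_5$. Let $q$ be the rank of the sentence, and take $t$ from Lemma~\ref{lem:cut}.

A {\em fragment} of $F$ is a structure of this kind with at most $t$ terminals, in which the nations on the $S$ side form $F$ and every other nation is a terminal. Call two colored graphs {\em equivalent} if their fragments realize the same set of types. There are finitely many equivalence classes.

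Suppose $F'$ is equivalent to $F$, and a host containing $F$ is in $\CC$. By Lemma~\ref{lem:cut}, in some valid witness a set $B$ of at most $t$ vertices separates $S$. Then $B$, $S$ and the points adjacent to $S-B$ form a fragment of $F$, glued to the rest of the structure along $B$. Exchange it for a fragment of $F'$ of the same type. The sentence remains true, so the host with $F'$ in place of $F$ is in $\CC$. The converse holds by symmetry.

Finally, record for each colored graph the vector counting its vertices of each color. By Dickson's lemma, the vectors in one equivalence class have finitely many minimal elements. So if $F$ is larger than some $L(\tau)$, there is a smaller equivalent $F'$ that has no more vertices of any color. Identify its vertices with a proper subset of $S$, respecting colors. This is a safe reduction. \qed

\section{Shrinking Islands}\label{sec:island}

Here we prove Lemma~\ref{lem:island}. Fix an island $S$, with the notation of Definition~\ref{def:island}.

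\subsection{The Reduction}

Erase everything inside $D_0$ in $H_0$, and put back one erased nation $w$. For each point of $D_0$, add a new point adjacent to $w$ and to the two neighbors of that point along $D_0$. The result $H_0'$ is a valid witness of a graph $G_0'$, and passing from $G_0$ to $G_0'$ is our reduction. Let $M$ consist of the nations on or inside $D_0$ and their neighbors. All changes occur within $M$, which is connected both before and after, and which is at distance at least $\lambda+9$ from $C$.

A host $G$ is connected exactly when the reduced host $G'$ is, so we assume both are. We prove the two directions of safety together.

\begin{assume}
Either $(G_1,H_2,G_3)=(G',H_0,G)$ or $(G_1,H_2,G_3)=(G,H_0',G')$, and $G_1$ has a valid witness $H_1$.
\end{assume}

Let $G_2$ be the half-square of $H_2$. We will build a valid witness of $G_3$ from the outer part of $H_1$ and the inner part of $H_2$.

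Write $C=v_1\ldots v_\ell$, with indices modulo $\ell$, and let $U_i=N(v_i)\cap N(v_{i+1})$. A narrow nation is in at most one $U_i$. Adapting a notion from~\cite{CGP}, call an edge {\em crossable} if both its ends are in one $U_i$. In any of our graphs, let $Y_0$ consist of the nations of $\Theta$, their neighbors, and all nations not in $S$. This set is connected and has no neighbor on $C$. Let $Y$ consist of the nations reachable from $Y_0$ by paths that avoid $C$ and use no crossable edge.

Any witness has a cycle $D=v_1p_1\ldots v_\ell p_\ell$. An adjacency between its two sides must use some $p_i$, and so is crossable. Hence $Y$ lies on one side, which we call the {\em outside}. Applying this to $H_0$ shows that $Y$ avoids $M$, that $Y\cap S$ is the same in all our graphs, and that every nation of $Y$ is narrow.

\begin{fact}\label{fac:small}
In $G_1$ or $G_2$, let $W$ be a set of order at most $2^7$ that avoids $Y_0$. If no edge leaving $W$ has an end in $M$, then $|W|\le\lambda$.
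\end{fact}

\begin{proof}
In an unreduced host, $W$ and its neighbors lie in $S$, which contains no pocket. In a reduced host, $W$ contains all or none of what remains of $M$. Undoing the reduction preserves the order of $W$ and does not make it smaller.
\end{proof}

Call a cycle of a witness {\em small} if it has at most six vertices, its points are adjacent to $C$, and its nations are on or adjacent to $C$. Then $Y_0$ lies on one side. By Fact~\ref{fac:small} the other side has at most $\lambda$ nations, so it cannot contain $\ell-3$ nations of $C$.

In $H_1$ we choose $D$ with minimal outside. Then no outside point is adjacent to both $v_i$ and $v_{i+1}$. Indeed, such a point forms a small cycle with $v_ip_iv_{i+1}$, and substituting it for $p_i$ would shrink the outside. In $H_2$ we use the given cycle $D$, which has the same property.

\subsection{Sectors}\label{sub:sectors}

This subsection applies to both $H_1$ and $H_2$. A {\em spoke} of an outside nation $x$ is an edge $xp_j$, or a path $x\,s\,v_j$ through an outside point $s$. The spokes are internally disjoint. If they do not all have the same end, they cut the outside into {\em cells}, each bounded by two spokes and an arc of $D$. No spoke ends in the interior of such an arc, so $x$ is adjacent to no nation of the arc except its first and last.

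We say that sector $i$ is {\em active} if $Y$ meets $U_i$.

\begin{lemma}\label{lem:sector}
Each active sector $i$ is of one of two kinds.
\begin{enumerate}
\item It is {\em flat}: every outside nation of $U_i$ is on $p_i$.
\item It is {\em capped}: there is a cycle $v_i\,q\,x\,q'\,v_{i+1}\,p_i$, with $q,q'$ outside and $x\in Y$ not on $p_i$, which bounds a closed disc $T_i$ on the outer side of $D$. This {\em cap} avoids $Y_0$ and contains all outside nations of $U_i$.
\end{enumerate}
In the second case, the nations of $T_i-C$ have no neighbors on $C$ other than $v_i,v_{i+1}$. If one of them shares a point other than $p_i$ with a nation $y\notin T_i$, then $y$ is adjacent to $x$ and $y\in Y-U_i$.
\end{lemma}

\begin{proof}
Suppose the sector is not flat. Any outside $x\in U_i$ that is not on $p_i$ lies on a small cycle of the stated form, where for now we allow $q=p_{i-1}$ and $q'=p_{i+1}$. Its disc $T$ on the outer side of $D$ avoids $Y_0$. Choose the cycle with $T$ maximal. An outside nation of $U_i-T$ could not be on $p_i$, and its own cycle would avoid the interior of $T$ and bound a larger disc. So $T$ contains all outside nations of $U_i$, and in particular meets $Y$.

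Suppose $x\notin Y$. Consider the cell of $x$ that contains $Y_0$. Its arc has at least three nations, since otherwise the cell would be bounded by a small cycle with the rest of $C$ on the other side. The cell is not part of $T$, so some non-crossable edge $yy'$ of $Y$ leaves it. A common point of $y$ and $y'$ then lies on the boundary of the cell but not on $D$. So it is adjacent to $x$ and to an end $v_j$ of the arc. The edges $xy$ and $xy'$ are crossable because $x\notin Y$. Since $y,y'$ are narrow neighbors of $v_j$ and $yy'$ is not crossable, one of these two edges lies within $U_{j-1}$ and the other within $U_j$. Thus $x$ is adjacent to both $v_{j-1}$ and $v_{j+1}$. But one of these is neither first nor last on the arc, a contradiction.

So $x\in Y$. Therefore $x$ is narrow and $q,q'$ are outside, and the points of $T$ have no neighbors on $C$ other than $v_i,v_{i+1}$. A nation $y$ as in the last statement is reached through $x$, $q$ or $q'$. So it is an outside neighbor of $x$ that is not in $U_i$. The edge $xy$ is then not crossable, and $y\in Y$.
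\end{proof}

\subsection{Cutting the First Witness}

We use superscripts 1 and 2 to tell the witnesses apart. Let $A$ consist of the nations reachable from $Y$ by paths of $H_1-D^1$ whose nations all lie in $Y$ or in caps. Let $I$ consist of the nations not in $A\cup C$. Let $A_i$ be the set of nations of $A$ on $p_i^1$. Let $I_i$ be the set of nations of $I$ on $p_i^1$ if $A_i\ne\emptyset$, and let it be empty otherwise. Put $Q_i=I_i\cup\{v_i,v_{i+1}\}$, which is a clique. All nations of $A$ are narrow, and $A$ meets $U_i$ only if sector $i$ is active.

\begin{claim}\label{cl:cut}
The edges between $A$ and $I$ are exactly the pairs in $\bigcup_iA_i\times I_i$. Moreover $A-Y$ is the union of pairwise nonadjacent sets $K_i\subseteq T^1_i$. Every component of $K_i$ has a neighbor in $Y$, and all edges between $K_i$ and $Y$ lie within $U_i$.
\end{claim}

\begin{proof}
Suppose $a\in A$ and $u\in I$ are adjacent but share no point of $D^1$. Then $u$ is outside, and by the definition of $A$ it is in no cap. By Lemma~\ref{lem:sector}, $a$ is in no cap either. So $a\in Y$, and the edge lies within some $U_i$. This sector must be flat, so both nations are on $p^1_i$, a contradiction.

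By Lemma~\ref{lem:sector}, each component of $A-Y$ lies in a single cap $T^1_i$. It has an edge to $Y$ since $A$ is connected. Every such edge is crossable, and so lies within $U_i$.
\end{proof}

We put $K_i=\emptyset$ when there is no cap. A cap has at most $\lambda$ nations in its interior, so $K_i$ and its neighbors avoid $M$. We may therefore define $A=Y\cup\bigcup_iK_i$ and $I$ in $G_2$ and $G_3$ too, and the adjacencies described in Claim~\ref{cl:cut} are the same there. The graph $G_3$ agrees with $G_1$ on $A\cup C$ and with $G_2$ on $I\cup C$.

\subsection{Preparing the Second Witness}

The difficulty is that $Q_i$ need not lie on one point of $H_2$. We will manufacture such a point out of nations of $A$, whose mutual adjacencies in $H_2$ we no longer need.

First we flatten each capped sector $i$ of $H_2$. Draw a copy $v_i\,q_+\,x_+\,q'_+\,v_{i+1}$ of the path $v_i\,q\,x\,q'\,v_{i+1}$ just outside $T^2_i$. Transfer to the three new vertices all edges at $q,x,q'$ that lie outside $T^2_i$. Between the two paths put a new point adjacent to $v_i,x,v_{i+1},x_+$, and let it be the new $p^2_i$. Move the nations of $Y\cap T^2_i$ from $Y$ to $K_i$, and add $x_+$ to $Y$.

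This operation keeps a full witness full. It destroys only adjacencies between a nation of $T^2_i-C$ and a nation of $Y-U_i$ beyond the cap. Such an edge is not crossable, so both its ends were in $Y$, and its outer end is now adjacent to $x_+$. Thus the new $Y$ is still connected by non-crossable edges. Each moved nation had such a path to $Y_0$, leaving the cap through $x$, $q$ or $q'$. So the enlarged $K_i$ is connected and contains $x$, and it meets the new $Y$ only at $p^2_i$.

After these operations every active sector is flat. The sets $K_i$ are still pairwise nonadjacent and satisfy the last sentence of Claim~\ref{cl:cut}. The neighbors of $K_i\cup(Y\cap U_i)$ in $I\cup C$ are exactly $Q_i$.

For each active $i$, let $\Sigma_i$ be the subgraph induced by $K_i$, the points adjacent to $K_i$, and $p^2_i$. These subgraphs are disjoint. A nation of $U_i$ with a neighbor in $Y\cap U_i$ is on $p_i^2$: if it is outside, this is flatness, and if it is inside, the adjacency must cross $D^2$ there. It follows that $\Sigma_i$ is connected, and that its neighbors in $I\cup C$ are exactly $Q_i$.

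Contract each $\Sigma_i$ to a point $p_i^*$ and remove loops. Then delete $Y$ and all other points adjacent to $Y$. Call the resulting plane multigraph $H^*$, and let $D^*$ be the image of $D^2$. The half-square of $H^*$ is $G_2[I\cup C]$. Indeed, points with no neighbor in $A$ are untouched, while two nations of $I\cup C$ with a common neighbor in $A$ lie in $Q_i$ for some active $i$.

A non-crossable edge of $Y$ uses no point of any $\Sigma_i$. So the deleted vertices form a connected set, and lie in one face $\varphi$ of $H^*$, outside $D^*$. Every $p^*_i$ is on $\varphi$.

\subsection{Gluing}\label{sub:glue}

First suppose that holes are allowed. Remove parallel edges from $H^*$, keeping those of $D^*$.

\begin{claim}\label{cl:port}
If $a\in A$ is adjacent to $v_j$ but $a\notin A_{j-1}\cup A_j$, then $v_j$ is on $\varphi$.
\end{claim}

\begin{proof}
If $v_j$ is an end of a sector that we flattened, then it shared a deleted point with $x_+$, and we are done. Suppose it is not.

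\case{1} $a$ is in no cap of $H_1$. Then $a\in Y$, and by flatness in $H_1$ it is in no $U_i$. It was not moved to any $K_i$. So all its points were deleted, and one of them was adjacent to $v_j$.

\case{2} $a$ is in a cap $T^1_i$, so that $v_j\in\{v_i,v_{i+1}\}$. The nation $x$ bounding this cap has no neighbor in $I$, by Claim~\ref{cl:cut}. It is on $p^2_i$, since the sector is flat in $H_2$. So no nation of $I$ is on $p_i^2$, and by flatness $I_i$ lies inside $D^2$. Hence $p_i^*$ has no edge outside $D^*$, and the path $v_ip_i^*v_{i+1}$ is on $\varphi$.
\end{proof}

Let $J$ be the subgraph of $H_1$ formed by $A$, the points adjacent to $A$, and their edges to $A\cup C$. It is drawn in the closed disc outside $D^1$. Drop its edges that belong to $D^1$, and its edges to nations of $C$ that are not on $\varphi$. We attach what remains to $H^*$, identifying $p^1_i$ with $p^*_i$ whenever $A_i\ne\emptyset$. All attachments lie on $\varphi$. Disjoint arcs from them to a small disc in $\varphi$ arrive in their cyclic order on $D^*$, so $J$ can be drawn inside $\varphi$.

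The result is a witness of $G_3$. Edges within $A$ come from $J$, and edges within $I\cup C$ come from $H^*$. The edges between these sets are correct by Claims~\ref{cl:cut} and~\ref{cl:port}. The point $p_i^*$ has degree two or has the same neighbors as $p^1_i$, and no other point has gained a neighbor. So this is a $k$-witness.

\subsection{Closing the Holes}

In the hole-free case we keep the parallel edges of $H^*$. It is connected, because a path of $G_2$ from $I$ to $C$ can enter $A$ only from some $I_i$. Each face other than $\varphi$ either comes from a single face of $H_2$ with both nations in $I\cup C$, or comes from faces incident with one $K_i$ and has all its nations in $Q_i$. So these faces are dominated.

\begin{claim}\label{cl:walk}
Every sector is active. The part of the boundary walk of $\varphi$ between $p_i^*$ and $p_{i+1}^*$ contains $v_{i+1}$, and all its nations lie in $Q_i\cup Q_{i+1}$.
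\end{claim}

\begin{proof}
Consider a step $w\,s\,w'$ of the walk, where $s$ is a point. We show that $w,w'\in Q_j$ for some active $j$. This is clear if $s=p_j^*$. Otherwise $s$ has all its edges from $H_2$, and the corner belongs to a face $w\,s\,w'\,s'$ of $H_2$. That face became part of $\varphi$, so $s'$ was deleted. Thus $w$ and $w'$ have a common neighbor in $Y$, as required.

So some sector $a$ is active. If it were the only one, all nations on $\varphi$ would be in $Q_a$. By Case~1 of Claim~\ref{cl:port}, the set $A$ would then have no neighbors on $C$ except $v_a,v_{a+1}$. Then $I\cup C$ would have order at most four, contradicting Fact~\ref{fac:small}.

Draw disjoint arcs from the interior of $\varphi$ to all the $p_j^*$. They cut the outside of $D^*$ into regions, and the walk into parts. Consider the part between consecutive active sectors $a\ne b$. A nation of $I$ on it belongs to some $Q_j$. It is adjacent to $p_j^*$, so $j\in\{a,b\}$. It is outside $D^2$ and hence narrow, so $j$ is unique. No step of this part joins two different nations of $C$, since the sectors in between are inactive. So each step lies in $Q_a$ or $Q_b$. The part begins in $Q_a$ and ends in $Q_b$, so it visits a nation of both. This can only be $v_{a+1}=v_b$.
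\end{proof}

Thus all of $C$ is on $\varphi$. We glue as before, along the arcs just drawn, without dropping any edge at $C$ except those of $D^1$. It remains to examine the faces into which $J$ cuts $\varphi$. They correspond to the outside faces of $J\cup D^1$.

Let $f$ be such a face that is not a face of $H_1$, and let $a\in A$ be on its boundary. The face of $H_1$ at this corner has its other nation $u$ in $I$, since otherwise it would equal $f$. By Claim~\ref{cl:cut}, $a\in A_j$ and $u\in I_j$ for some $j$, and the edge $up_j^1$ puts $p^1_j$ on the boundary of $f$.

It follows that every $A_i$ is nonempty. Otherwise sector $i$ is capped in $H_1$, and the face $f$ on the outer side of $p^1_i$ lies in the cap. It is not a face of $H_1$, since no outside point is adjacent to both $v_i$ and $v_{i+1}$. It has a nation of $A$ on its boundary, and the last paragraph puts that nation in $A_i$ after all.

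Now $J-D^1$ is connected and attached to every $p_i^1$. So each outside face $f$ meets $D^1$ in one possibly empty subpath of some $p^1_iv_{i+1}p^1_{i+1}$. If the subpath has no edge, then gluing does not change $f$, and $f$ is a face of $H_1$ or has all its nations in one clique $A_j$. If it has an edge, all nations of $A$ on $f$ are adjacent to $v_{i+1}$. By Claim~\ref{cl:walk}, $v_{i+1}$ dominates the glued face.

Finally, $G_3$ is 2-connected. After deleting any one nation, a nation of $A$ can still reach $C$ in $G_1$. We follow this path until it leaves $A$, arriving in $C$ or in some $I_i\subseteq U_i$. A nation of $I$ reaches $C$ in the same way using $G_2$. Delete the points of degree one and apply Lemma~\ref{lem:fill}. This completes the proof of Lemma~\ref{lem:island}. \qed

\section{Finding Many Reductions}\label{sec:many}

Here we prove Lemma~\ref{lem:progress}. Let $G\in\CC$, and let $H$ be a connected valid witness with fewer than $8n$ edges. Put a new vertex in each face of $H$, and join it to every corner of that face at a point. The resulting bipartite plane multigraph $H^+$ has $O(n)$ vertices. Each of its faces has length four and contains exactly one nation. Distances and balls in this section refer to $H^+$. Every vertex is within distance two of a nation, so every fifth vertex of a shortest path yields a different nation.

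Let $X$ be a nonempty set of vertices such that each component of $H^+-X$ has at most $r$ vertices. Let $G_X$ be the graph on the nations outside $X$ whose edges are the edges of $G$ whose ends share no point of $X$. A {\em good set} is a reducible set of at most $r$ nations that is connected in $G_X$. A {\em bundle} is a family of $\mu\nu$ disjoint lists with a common signature, each connected in $G_X$ and of length at most $\mu$. We will show that a good set or a bundle exists whenever $|X|\le n/c$, for a constant $c$ that does not depend on $r$.

\subsection{Deep Vertices}

Call a vertex $z$ {\em $R$-deep} if $\Ball(z,R)$ avoids $X$, and all of $X$ lies in one face of the subgraph induced by this ball.

\begin{lemma}\label{lem:deep}
There is a constant $R$, independent of $r$, such that if some vertex is $R$-deep, then there is a good set.
\end{lemma}

We choose $\rho$ large in terms of $\lambda$ and $L$, and put $j=2\rho+1$, $g=3\rho+4$ and $s=2g+2$. We then choose $s'\ge2s$ large in terms of $s$ and $L$, and put $R=s+s'+12$.

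Let $z$ be $R$-deep. The {\em inside} of a cycle is its side without $X$, and it {\em encloses} what lies there. A sum of cycles modulo two encloses what an odd number of them enclose.

If $y$ is within distance $R-i-4$ of $z$, then $H$ has a cycle in $\Ball(y,i+4)$ that encloses $\Ball(y,i)$. Indeed, add the boundaries of those faces of $H$ whose new vertex is in $\Ball(y,i+2)$. The sum lies in $\Ball(y,i+4)$, avoids $\Ball(y,i)$, and encloses $y$.

So take a cycle $\Theta$ of $H$ in $\Ball(z,R-1)$ enclosing $\Ball(z,R-5)$, and let $S$ be the set of nations on or inside it. Then $|S|\le r$. No point adjacent to $S$ is in $X$, so $S$ is connected in $G_X$. If $S$ contains a pocket we are done, so we show that it is an island under:

\begin{assume}\label{ass:nopocket}
$S$ contains no pocket.
\end{assume}

\begin{claim}\label{cl:hull}
There are a vertex $y\in\Ball(z,s)$ and a cycle $E$ of $H^+$ in $\Ball(z,R-12)$ that encloses $\Ball(y,\rho)$ and has the following property. Every path of length at most four with its ends on $E$ and its interior outside $E$ is longer than some arc of $E$ between its ends.
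\end{claim}

\begin{proof}
Let $E(y,i)$ be a shortest cycle in $\Ball(y,i)$ enclosing $\Ball(y,\rho)$, chosen with maximal inside. If it lies in $\Ball(y,i-2)$ then it has the stated property, since otherwise we could reroute it along the path.

\case{1} Some cycle of length at most $5s$ in $\Ball(z,s)$ encloses a ball $\Ball(y,\rho)$ with $y\in\Ball(z,s)$. Then $E=E(y,s')$ has length at most $5s$. If it left $\Ball(y,s'-2)$, it would enclose $\Ball(y,s'-3s)$. The nations inside it form a set of order at most $2^{5s+1}$, which would be a pocket by the choice of $s'$. So $E$ is as required.

\case{2} There is no such cycle. We show that $E=E(z,s)$, whose length now exceeds $5s$, lies in $\Ball(z,s-2)$. Call distance from $z$ {\em level}, and suppose that $E$ has a vertex of level at least $s-1$. Through this vertex take a maximal subpath $\gamma$ of $E$ that has length at most $3s$ and stays at levels $g$ and above. Either $\gamma$ has length $3s$ or both its ends have level $g$. In both cases its length exceeds the sum of the levels of its ends. Let $\pi_1,\pi_2$ be the paths from these ends to $z$ in a breadth-first tree.

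No vertex of level $j+1$ or $j+2$ is within distance $\rho+1$ of both $\pi_1$ and $\pi_2$. Otherwise, go down $\pi_1$, across through that vertex, and up $\pi_2$. This walk $\gamma'$ avoids $\Ball(z,\rho)$, and its length is at most the sum of the levels of its ends. One of the closed walks $\gamma+\gamma'$ and $(E-\gamma)+\gamma'$ encloses $z$. The first has length at most $5s$, and the second is shorter than $E$. Both are impossible.

Let $\beta=\gamma+\pi_1+\pi_2$ modulo two. Consider the faces enclosed by $\beta$ that have a vertex of level at most $j$, and add their boundaries. On edges with an end of level at most $j$, this sum agrees with $\beta$. There it is a path between the vertices of $\pi_1$ and $\pi_2$ at level $j+1$. Its remaining edges therefore contain a path between the same vertices within levels $j+1$ and $j+2$. On this path take $y$ at distance exactly $\rho+1$ from $\pi_1$. Then $y$ is at distance more than $\rho$ from $\pi_2$ and from $\gamma$, and it lies on a face enclosed by $\beta$. So some cycle of $\beta$ encloses $\Ball(y,\rho)$. Its length is at most $5s$, a contradiction.
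\end{proof}

Let $W$ be the set of nations on or inside $E$. If a nation $b\notin W$ has distinct neighbors $v,v'\in W$, then $v$ and $v'$ are adjacent. Otherwise $H$ has a path $v\,q\,b\,q'\,v'$, and the part of it through $b$ between two visits to $E$ has length two, three or four. By Claim~\ref{cl:hull} and parity, its ends are joined by an arc that is shorter by at least two. This is impossible for length two, and gives $v,v'$ a common point otherwise.

By Assumption~\ref{ass:nopocket} and the choice of $\rho$, every cycle of $H$ inside $\Theta$ that encloses $\Ball(y,\rho-5)$ has at least $\lambda+4$ nations. Call such a cycle {\em admissible} if its nations lie in $W$ and induce a cycle of $G$. To find one, take a cycle of $H$ in $\Ball(y,\rho)$ enclosing $\Ball(y,\rho-4)$. Then take a shortest cycle of $H$ that encloses $y$ and uses only nations of the first. It has no chord in $G$, since a chord splits it into two shorter closed walks, one of which encloses $y$.

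Let $D$ be an admissible cycle with maximal inside, and let $C$ be its cycle of nations. No outside point is adjacent to two nations of $C$, since it would give a larger admissible cycle or a 4-cycle enclosing the ball. Suppose an outside nation $b$ is wide. Then $b\in W$. Consider the cell of $b$ containing $X$, as in Section~\ref{sub:sectors}. The nation $b$ is adjacent only to the first and last nations of its arc. Since $b$ is wide, the arc does not contain all of $C$. So the boundary of the cell is admissible and has a larger inside, a contradiction.

Finally, let $D_0$ be a cycle of $H$ in $\Ball(y,14)$ enclosing $\Ball(y,10)$. Distances in $G$ are at least half of those in $H^+$. So for large $\rho$ all conditions of Definition~\ref{def:island} hold, with $G_0=G$ and $H_0=H$. This proves Lemma~\ref{lem:deep}. \qed

\subsection{Shallow Graphs}

Put $b=4R+4$, $\mu=L(2^{b+1})$, $\nu=L(2^\mu)+1$ and $\kappa=\mu^3\nu2^{b\mu}$. We require $r\ge3(\kappa+b)$.

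\begin{lemma}\label{lem:piece}
Let $S_0$ be a set of nations outside $X$ with $\kappa\le|S_0|\le r$, and let $B$ be a set of at most $b$ other vertices. Suppose that every point adjacent to $S_0$ either is in $B$, or is outside $X$ and has all its nations in $S_0\cup B$. Then there is a good set or a bundle.
\end{lemma}

\begin{proof}
Let $A$ be a component of $G_X[S_0]$. If $u\in A$ is adjacent to $v\notin A$, then either $v\in B$ or the two share a point of $B$. So $A$ has order at most $2^{b+1}$, and it is a good set if $|A|>\mu$.

Otherwise there are at least $\kappa/\mu$ components. Write each as a list, and record for each entry which points of $B$ it is on and which nations of $B$ it is adjacent to. There are at most $\mu2^{b\mu}$ records, so $\mu\nu$ lists share one. They have a common signature: let $\sigma_j$ consist of the nations recorded for entry $j$ and all nations on the points recorded for it.
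\end{proof}

\begin{lemma}\label{lem:unavoid}
There is a constant $c$, independent of $r$, such that if $|X|\le n/c$, then there is a good set or a bundle.
\end{lemma}

\begin{proof}
Take a maximal family of disjoint cycles of $H^+-X$ that have length at most $2R+1$ and have vertices of $X$ on both sides. They do not cross, so they split $X$ in at most $2|X|$ different ways.

Suppose $5\kappa+10$ of them split $X$ in the same way. These are nested, and the annulus between the two extreme ones avoids $X$. Let $B$ be the vertex set of those two cycles. A shortest path between them has length at least $5\kappa+9$. So the component of $H^+-B$ containing its interior has at least $\kappa$ nations, and at most $r$. Lemma~\ref{lem:piece} applies.

Otherwise, add the vertices of all the cycles to $X$, obtaining $X^*$ with $|X^*|=O(|X|)$. A vertex at distance more than $R$ from $X^*$ is $R$-deep. Indeed, if a cycle in its ball separated $X$, so would a fundamental cycle of a breadth-first tree, contradicting maximality. By Lemma~\ref{lem:deep} we may therefore assume that $H^+$ has a spanning forest of depth at most $R$ whose roots are $X^*$.

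The duals of the non-forest edges form a connected graph on the faces of $H^+$, of maximum degree four. It consists of a spanning tree and $|X^*|-1$ extra edges; mark the ends of the extra edges. Assign each nation to one incident face, and weigh a set of faces by the number of nations assigned to it. Root the tree at a leaf and repeatedly cut off a lowest subtree of weight at least $\kappa+b$. This partitions it into subtrees of weight less than $3(\kappa+b)$, all but at most one having weight at least $\kappa+b$. More than half of the subtrees have at most two tree edges leaving them. So if $c$ is large, one such subtree $\Phi$ is unmarked and has weight at least $\kappa+b$.

The boundary of $\Phi$ has even degrees and at most two non-forest edges. Hence its vertices lie on the forest paths from the ends of those edges to their roots. Let $B$ be the vertex set of these paths, so $|B|\le b$. Every root incident with $\Phi$ is in $B$. Otherwise its tree would miss the boundary, and so all faces around that tree would be in $\Phi$. The duals of the edges leaving the tree would then contain a cycle within $\Phi$, which is unmarked.

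Let $S_0$ consist of the nations incident with $\Phi$ and not in $B$. All their faces are in $\Phi$, so $\kappa\le|S_0|\le3(\kappa+b)$. Likewise a point adjacent to $S_0$ and not in $B$ has all its faces in $\Phi$. So Lemma~\ref{lem:piece} applies.
\end{proof}

\subsection{Searching Without the Witness}

Put $\varepsilon=1/(9c)$. We must show that the graph $\Gamma$, which is computed from $G$ alone, contains the edges that matter. The first statement below reflects the known fact that map graphs have no large co-matchings~\cite{FPST}.

\begin{lemma}\label{lem:gamma}
We have $|\Gamma(u)|\le h(1)d$ for every low $u$. If $d$ is large enough, there is a set $X_1$ of at most $4\varepsilon n$ vertices of $H$ such that $v\in\Gamma(u)$ whenever $u,v$ are adjacent low nations outside $X_1$ that share no point of $X_1$.
\end{lemma}

\begin{proof}
For the first statement we may assume $\deg(u)>d$. Cover $\Gamma(u)$ by a minimal family of the sets $N[u]-N[u_i]$ in its definition. Each contains some $v_i$ that lies in none of the others. Thus $v_i\in N[u_j]$ exactly when $i\ne j$. By Lemma~\ref{lem:hub} the family has fewer than $h(1)$ members, each of size at most $d$.

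For the second, let $e=\lceil8/\varepsilon\rceil$, $a_1=1$, $a_{i+1}=\lceil48(ea_i+1)/\varepsilon\rceil$ and $d=2ea_e$. For some $i\le e$, the points with degree in $(a_i,a_{i+1}]$ have at most $\varepsilon n$ edges in total. Call the points of larger degree {\em big}; there are at most $8n/a_{i+1}\le\varepsilon n$ of them. Put into $X_1$ the big points, the nations on points with degree in $(a_i,a_{i+1}]$, and the nations on more than $e$ points.

The {\em type} of a remaining low nation is the set of big points that it is on. Such a nation has at most $ea_i$ neighbors through other points. By planarity there are at most six nonempty types per big point: one of size one, three of size two, and two larger. Add to $X_1$ the members of each nonempty type having at most $ea_i+1$ members. This adds at most $\varepsilon n$ nations.

Let $u,v$ be as in the statement. If $\deg(u)\le d$ there is nothing to prove. Otherwise the type of $u$ is nonempty and disjoint from that of $v$. So it has a member $u'$ that is not adjacent to $v$. This $u'$ is a low neighbor of $u$ with $|N[u]\mathbin{\triangle}N[u']|\le2ea_i\le d$, and $v\in N[u]-N[u']$.
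\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:progress}]
By Lemma~\ref{lem:gamma}, Step~2 does not reject. By the planar separator theorem~\cite{LT}, if $r$ is large in terms of $\varepsilon$, we can remove at most $\varepsilon n$ vertices from $H^+$ and leave components with at most $r$ vertices.

Suppose Step~5 rejects. Let $X$ consist of these separator vertices, $X_1$, the high nations, the nations removed from $\Gamma$, the selected nations, and one arbitrary vertex. Then $|X|\le9\varepsilon n=n/c$, and $G_X$ is a subgraph of $\Gamma$. So Lemma~\ref{lem:unavoid} gives a good set or a bundle that avoids all selected sets. A good set contradicts the maximality in Step~3. Each list of a bundle must meet the unfinished collection of its group in Step~4. But that collection has fewer than $\mu\nu$ nations, and the bundle has $\mu\nu$ disjoint lists.
\end{proof}

\section{Time Analysis}\label{sec:time}

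\subsection{Deciding}

We keep degrees and doubly linked adjacency lists. We claim that a round takes $O(n(\Delta+1))$ time. It never scans the list of a high nation.

Renumber the nations, radix sort the closed neighborhoods of the low ones, and concatenate them. In time linear in this string we can prepare for constant-time longest common prefix queries~\cite{F97,HT84}. As in~\cite{LV}, we compare two lists by jumping over their common stretches. After $O(d)$ queries we have either listed their symmetric difference or found that it has more than $d$ elements. This implements Step~2.

The degree of $\Gamma$ is bounded, so Steps~3 and~4 consider $O(n)$ sets and lists. Each pattern or signature is computed in $O(\Delta+1)$ time, and the signatures are grouped by radix sort. Each reduction also takes $O(\Delta+1)$ time. This proves the claim.

Let $n_i$ and $\Delta_i$ be the values in round $i$, and let $e_1\ge e_2\ge\cdots$ be the degrees of the input graph. Reductions create no nations, and a round raises a degree by at most $r$. More than $\varepsilon n_i$ nations have degree at least $\Delta_i$ in round $i$, so
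\[
\Delta_i\le e_{\lceil\varepsilon n_i\rceil}+ri .
\]
Also $n_i\le(r/\varepsilon)(n_i-n_{i+1})$, where we put $n_{i+1}=0$ after the last round. Thus $\sum_i(ri+1)n_i=O(n)$, and
\[
\sum_in_i\,e_{\lceil\varepsilon n_i\rceil}\;\le\;\frac r\varepsilon\sum_i\ \sum_{n_{i+1}<j\le n_i}e_{\lceil\varepsilon j\rceil}\;=\;\frac r\varepsilon\sum_{j=1}^ne_{\lceil\varepsilon j\rceil}\;=\;O(m).
\]
So the total time is $O(n+m)$. For finite $k$, Theorem~\ref{thm:wit} lets us reject as soon as we have read more than $4kn$ edges, and the time is $O(n)$.

\subsection{Building the Witness}

Starting from a witness of the final graph, we undo the rounds in reverse order. In each round we embed the current witness~\cite{HT74}, undo the island reductions, and then undo the pocket reductions. For a reduced set $S'$, let $H_{S'}$ consist of $S'$, the points adjacent to it, and all the edges of these points. We show that one reduction can be undone in time linear in the size of $H_{S'}$.

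For an island, the table stores $H_0$. After we discard superfluous points of degree at most two, only $O(1)$ points have all their nations in $S'$. The construction of Section~\ref{sec:island} changes the witness only at such points. It is determined by the embedded subgraph formed by $S'$, these points, and one point for each other edge within $S'$. So it takes constant time and maintains the embedding.

For a pocket, $H_{S'}$ is planar and its components have bounded diameter, so it has bounded treewidth. On such graphs one can evaluate a fixed MSO formula, and find vertex and edge sets satisfying it, in linear time~\cite{ALS,B96}. If $k$ is finite, we find in this way a separator $B$ as in Lemma~\ref{lem:cut}. If $k=\infty$, the lemma guarantees one after $H_{S'}$ is made tight as a witness of its own half-square. The effect of tightening is described by two edge sets: the edges kept, and the edge from each replaced point to its nation $c$. We therefore search for two such sets that preserve the half-square, together with $B$. Applying them preserves the planarity and half-square of the whole witness. We then compute the type of the fragment, and replace it by a stored fragment as in Section~\ref{sec:pocket}.

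Each step adds $O(1)$ edges, apart from tightening, which doubles any edge at most once. So only $O(\sum_{j\ge i}n_j)=O(n_i)$ edges ever exist while we undo round $i$. The sets $S'$ of that round are disjoint, and their points have degree at most $\Delta_i+r+1$. Hence the graphs $H_{S'}$ have total size $O(n_i(\Delta_i+1))$, and the same sum as before applies. This completes the proof of Theorem~\ref{thm:main}. \qed

\section{Concluding Remarks}

The running times are optimal up to constant factors, but the tables make the algorithms impractical. Our use of Dickson's lemma does not even bound their size. A short explicit list of reductions would be much preferable.

We have not obtained linear time when $k$ is part of the input, or for hole-free maps with unbounded $k$. In both cases the missing step is Lemma~\ref{lem:pocket}. Its proof needs a bounded description of how a piece can sit in a witness. In the first case that description would have to count the nations at a point. In the second, tightening a witness may open holes.

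\end{document}
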